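\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Mean-field critical behavior of loop percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study percolation of the random walk loop soup on $\Z^d$ with intensity $\alpha$ and killing $\kappa\ge0$, for the nearest neighbor walk in high dimension and for sufficiently spread-out walks in every dimension $d>6$. This includes the soup without killing, whose correlations decay polynomially. We prove that the critical two-point function is asymptotic to a multiple of $|x|^{2-d}$, that the transition is sharp, and that the susceptibility, the percolation probability, the critical cluster size and the critical one-arm probability have mean-field exponents. For the nearest neighbor soup without killing, the critical intensity is $2d-\frac92+O(1/d)$, which disproves a conjecture of Makowiec and Sapozhnikov. The proof is a lace expansion over pivotal loops, whose diagrams are all estimated at once by packing spanning trees.
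\end{abstract}

\maketitle

\section{Introduction}

Let $\cN\subset\Z^d$ be the set of nearest neighbor steps or the set of spread-out steps,
\[
\text{(NN)}\quad \cN=\{x:|x|=1\},\qquad\qquad \text{(SO)}\quad \cN=\{x:0<\|x\|_\infty\le L\}.
\]
A \emph{based loop} of length $n\ge2$ is a sequence $(v_1,\dots,v_n)$ whose increments, including $v_1-v_n$, lie in $\cN$. For $\kappa\ge0$, give it the weight
\[
\frac1n\big((1+\kappa)|\cN|\big)^{-n}.
\]
Forgetting the base point turns these weights into a measure $\mu_\kappa$ on \emph{loops}. The \emph{loop soup} is the Poisson process with intensity $\alpha\mu_\kappa$, and $\P_{\alpha,\kappa}$ is its law. We write $u\lr v$ if $u=v$ or if $u$ and $v$ are joined by a sequence of successively intersecting loops of the soup. Put $\cC(u)=\{v:u\lr v\}$. The percolation probability and the susceptibility,
\[
\theta(\alpha,\kappa)=\P_{\alpha,\kappa}(|\cC(0)|=\infty),\qquad \chi(\alpha,\kappa)=\E_{\alpha,\kappa}|\cC(0)|,
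\]
define two thresholds,
\[
\alpha_c(\kappa)=\inf\{\alpha:\theta(\alpha,\kappa)>0\}\ \ge\ \alpha_\#(\kappa)=\sup\{\alpha:\chi(\alpha,\kappa)<\infty\}.
\]

Makowiec and Sapozhnikov \cite{MS26} solved this model on regular trees. They showed that the two thresholds agree, described the critical curve, and found mean-field exponents for $\chi$ and $\theta$ wherever the curve is positive. Their method rests on a renewal structure along rays, which has no counterpart on $\Z^d$. The lattice model also has long-range dependence: for $\kappa=0$, a single loop joins $0$ to $x$ with probability of order $|x|^{4-2d}$. Here we determine the critical behavior of the lattice model in high dimensions.

\subsection{Results}
There are a number $d_0$ and numbers $L_0(d)$ such that Theorems~\ref{thm:two}--\ref{thm:reg} hold for all $\kappa\ge0$ in each of the following settings:
\begin{equation}\label{eq:setting}
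\text{(NN) with }d\ge d_0,\qquad\qquad\text{(SO) with }d\ge7\text{ and }L\ge L_0(d).
\end{equation}
Our main results are the first two theorems.

\begin{theorem}\label{thm:two}
There is $A=A(d,L,\kappa)\in(0,\infty)$ such that
\[
\P_{\alpha_c,\kappa}(0\lr x)=A|x|^{2-d}(1+o(1)),\quad\text{as }|x|\to\infty.
\]
\end{theorem}

\begin{theorem}\label{thm:exp}
For $t\in(0,1]$ and $n,r\ge1$, with constants depending on $d$, $L$ and $\kappa$,
\begin{gather}
\chi\big((1-t)\alpha_c,\kappa\big)\asymp t^{-1},\qquad \theta\big((1+t)\alpha_c,\kappa\big)\asymp t,\label{eq:gammabeta}\\
\P_{\alpha_c,\kappa}\big(|\cC(0)|\ge n\big)\asymp n^{-1/2},\label{eq:delta}\\
\P_{\alpha_c,\kappa}\big(0\lr x\text{ for some }|x|\ge r\big)\asymp r^{-2}.\label{eq:arm}
\end{gather}
\end{theorem}

Our expansion works below $\alpha_\#$, so part of the task is to identify this threshold.

\begin{theorem}\label{thm:sharp}
We have $\alpha_c(\kappa)=\alpha_\#(\kappa)$.
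\end{theorem}

The proof passes through a Lipschitz estimate for the critical curve.

\begin{theorem}\label{thm:reg}
If $s=(1+\kappa)/(1+\kappa')\in[\frac12,1)$, then
\[
s^{-2}\le\frac{\alpha_c(\kappa')}{\alpha_c(\kappa)}\le1+C(1-s),
\]
where $C$ depends only on $d$. In particular, $\alpha_c(\kappa)-\alpha_c(0)\asymp\kappa$ as $\kappa\downarrow0$.
\end{theorem}

\begin{remark}
Chang and Sapozhnikov \cite{CS16} conjectured that $\alpha_c(0)=\alpha_\#(0)$ for (NN) with $d\ge5$. Theorem~\ref{thm:sharp} confirms this for $d\ge d_0$. Their estimate $\P_{\alpha,0}(0\lr x)\asymp|x|^{4-2d}$, proved for $\alpha<\alpha_\#(0)$, therefore holds in the whole subcritical phase, and the exponent jumps to $2-d$ at $\alpha_c$. We do not compute $d_0$, and we prove nothing about (NN) with $d<d_0$.
\end{remark}

Finally, we locate the critical curve up to a vanishing error.

\begin{theorem}\label{thm:value}
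For \textup{(NN)}, uniformly in $\kappa\ge0$,
\[
\alpha_c(\kappa)=(1+\kappa)^2\Big(2d+\frac32\Big)-6+O\Big(\frac{(1+\kappa)^2}{d}\Big),\quad\text{as }d\to\infty.
\]
In particular, $\alpha_c(0)=2d-\frac92+O(1/d)$.
\end{theorem}

\begin{remark}
Up to $O(1/d)$, it was known that $2d-6\le\alpha_c(0)\le2d+\frac32$ \cite{CS16}. The value $2d-\frac32$ was conjectured in \cite{MS26}, since it is correct for the tree of degree $2d$. The discrepancy of $3$ is caused by the loops that go around a unit square.
\end{remark}

\subsection{Proof ideas}
Cutting a connection at pivotal loops gives an identity $\tau=\Pi+\Psi*\tau$ for the two-point function $\tau$. The difficulty is to bound $\Pi$ and $\Psi$. Each branch point of the usual percolation diagrams may now be a large loop, and one loop may play several roles, so there are too many diagrams to treat one by one.

We use only one feature that they share: they are $3$-edge-connected once their two ends are joined. By the theorem of Nash-Williams and Tutte, a $3$-edge-connected graph has three spanning trees with no edge common to all three. H\"older's inequality then bounds the diagram by the $\ell^{3/2}$ norms of its lines, and $|x|^{2-d}$ lies in $\ell^{3/2}$ exactly when $d>6$. There is enough room to remove two long lines first, which gives the decay $|x|^{4-2d}$.

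For (NN), the constants must not depend on $d$. We therefore close the bootstrap for the image of $\tau$ under a homomorphism $\Z^d\to\Z^7$. The true decay on $\Z^d$ is recovered afterwards, one power at a time.

To reach the supercritical side, we show that conditioning the cluster to avoid a sparse random set suppresses loops no more than extra killing does. This reduces sharpness to the Lipschitz continuity of $\alpha_\#(\kappa)$, which is a subcritical statement.

\subsection{Literature review}
Loop percolation on graphs was introduced by Le Jan and Lemaire \cite{LJL13}. On $\Z^d$, its subcritical phase was studied in \cite{CS16,Vog26,Gao26} and its supercritical phase in \cite{Cha17}. Betz, Drewitz, Klippel and M\"onch \cite{BDKM26} extended sharpness on trees to general Poisson zoos, and proved that $\alpha_\#(0)>\frac12$ on $\Z^d$ for $d\ge5$. On the metric graph, the critical intensity is $\frac12$ and the critical two-point function is explicit, by a coupling with the Gaussian free field \cite{Lup16,CDL24}. This is the starting point of the results for $d>6$ in \cite{Wer21,CD25}. No such formula is available at the critical point of the discrete soup.

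For Bernoulli percolation, the lace expansion is due to Hara and Slade \cite{HS90}, the analogue of Theorem~\ref{thm:two} to \cite{HHS03,Har08}, and the one-arm exponent to Kozma and Nachmias \cite{KN11}. See \cite{DMPS26,EGPS25} for other approaches. Lace expansions for Poisson random connection models appear in \cite{HHLM19,DH22}. They require a small triangle diagram, whereas the intersection graph of loops has a clique at every site.

Several of our tools are borrowed. The extraction of two long lines is an idea of Hara \cite{Har08}, and Lemma~\ref{l:dec} follows the method of Liu and Slade \cite{LS23}. The three spanning trees are those of Jaeger's $8$-flow theorem \cite{Jae79}. A different graph-theoretic treatment of diagrams is given in \cite{CFHJ25}. To derive the exponents we adapt arguments of Aizenman and Newman \cite{AN84}, Vanneuville \cite{Van23}, Dewan and Muirhead \cite{DM23}, Hutchcroft \cite{Hut22}, and Kozma and Nachmias \cite{KN09}.

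\subsection{Outline of the paper}
Section~\ref{s:pre} contains the analytic and probabilistic tools. In Section~\ref{s:two} we prove Theorem~\ref{thm:two} with $\alpha_\#$ in place of $\alpha_c$, assuming Proposition~\ref{p:lace}, which is proved in Section~\ref{s:lace}. Theorems~\ref{thm:sharp} and~\ref{thm:reg} are proved in Section~\ref{s:sharp}, Theorem~\ref{thm:value} in Section~\ref{s:value}, and Theorem~\ref{thm:exp} in Section~\ref{s:exp}.

\section{Notation and preliminary results}\label{s:pre}

\subsection{Notation}
Put $\delta=\one_{\{0\}}$ and
\[
\eps=\frac1{|\cN|},\qquad D=\eps\one_{\cN},\qquad \nu=\alpha\mu_\kappa,\qquad \lambda=\frac{\alpha\eps}{(1+\kappa)^2},\qquad\tau(x)=\P_{\alpha,\kappa}(0\lr x).
\]
For fixed $\kappa$ we use $\alpha$ and $\lambda$ interchangeably, and $\lambda_\#$ corresponds to $\alpha_\#$. We often treat a loop $\ell$ as a set of $|\ell|$ sites, and write $n(\ell)$ for its length. A loop of length two is a \emph{bond}. The bond $\{u,v\}$ has intensity $\lambda D(v-u)$. A function is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. We write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$.

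To treat both models together, we fix a homomorphism $\pr:\Z^d\to\Z^m$. For (SO), let $m=d$ and let $\pr$ be the identity. For (NN), let
\[
m=7,\qquad L=1,\qquad(\pr x)_j=\sum_{i\equiv j\bmod 7}x_i .
\]
For $y\in\Z^m$ and a function $f$ on $\Z^d$, put
\[
\langle y\rangle=1+|y|/L,\qquad\phi(y)=\langle y\rangle^{2-m},\qquad\bar f(y)=\sum_{x:\,\pr x=y}f(x).
\]
Note that $\overline{f*f'}=\bar f*\bar f'$.

The constants $c,C$ depend only on $m$ and on their subscripts. In particular, \emph{for \textup{(NN)} they do not depend on $d$}. Condition \eqref{eq:setting} means that $\eps$ is small in terms of such constants. The constants in $\lesssim$ and $\asymp$ may depend on $d,L,\kappa$, but not on $\alpha$. Since $m>6$,
\begin{equation}\label{eq:phi}
\sum_y\big(\phi(y)^{3/2}+\langle y\rangle^2\phi(y)^2\big)\le CL^m,\qquad\phi^2*\phi\le CL^m\phi,\qquad\phi^2*\phi^2\le CL^m\phi^2 .
\end{equation}

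\subsection{Green's function}
The following lemma will be applied both to the random walk and to the two-point function.

\begin{lemma}\label{l:dec}
Let $m\ge7$, $L\ge1$ and $n\ge3$ be arbitrary integers. Let $\Sigma:\Z^m\to\mathbb R$ be even, with
\[
\sum_y\langle y\rangle^2|\Sigma(y)|\le K,\qquad L^m\sum_y\langle y\rangle^{2n}\Sigma(y)^2\le K,\qquad1-\hat\Sigma(k)\ge\frac{|Lk|^2\wedge1}K
\]
for $k\in[-\pi,\pi]^m$. Let $h$ be the inverse Fourier transform of $1/(1-\hat\Sigma)$, and $h_2=h-\delta-\Sigma$.
\begin{itemize}
\item[(a)] If $n=m-1$, then $|h_2(y)|\le C_KL^{-m}\langle y\rangle^{2-m}$. If also $1-\hat\Sigma(k)\sim\sigma|k|^2$ as $k\to0$, then $|y|^{m-2}h_2(y)$ has a positive limit as $|y|\to\infty$.
\item[(b)] If $m\ge9$ and $n\le m-3$, then $|h_2(y)|\le C_KL^{-m}\langle y\rangle^{-n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s(k)=\hat\Sigma(k/L)$ on the torus $[-\pi L,\pi L]^m$, and let $F(s)=s^2/(1-s)$. Then
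\[
h_2(y)=(2\pi L)^{-m}\int e^{-ik\cdot y/L}F(s(k))\,dk.
\]
Let $\partial$ be the derivative in the direction of a largest coordinate of $y$. Interpolation between the first two assumptions and the Hausdorff--Young inequality give, for $0\le j\le n$,
\begin{equation}\label{eq:Lp}
\|\partial^js\|_p\le C_K\quad\text{whenever}\quad\frac{(j-2)_+}{2n-4}\le\frac1p\le\frac12 .
\end{equation}
Also $|\partial s(k)|\le C_K|k|$, because $\Sigma$ is even. The derivatives are weak ones, and the calculations with them are justified by truncating $\Sigma$.

Take a smooth partition of unity $1=\psi_\infty(k)+\sum_r\psi(k/r)$, where $r=1,\frac12,\frac14,\dots$, the function $\psi$ is supported in $\{\frac12\le|k|\le2\}$, and $\psi_\infty$ vanishes on $\{|k|\le1\}$. The $n$-th derivative of $\psi(k/r)F(s)$ is a sum of terms
\[
r^{-j_0}(\partial^{j_0}\psi)(k/r)\,F^{(l)}(s)\prod_{i=1}^l\partial^{j_i}s,\qquad j_0+\dots+j_l=n,\quad j_1,\dots,j_l\ge1,
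\]
in which $|F^{(l)}(s)|\le C_Kr^{-2l-2}$. Put $u=\sum_{i\ge1}(j_i-2)_+\in[0,n-2]$. By H\"older's inequality, the $L^1$ norm of such a term is at most
\[
C_K\,r^{u-n-2}\,r^{m(1-u/(2n-4))}\le C_K\big(r^{m-2-n}+r^{m/2-4}\big).
\]
The last step holds because the exponent is linear in $u$. Integrating by parts either $0$ or $n$ times, we see that scale $r$ contributes to $L^m|h_2(y)|$ at most
\begin{equation}\label{eq:scale}
C_K\min\Big\{r^{m-2},\ |y/L|^{-n}\big(r^{m-2-n}+r^{m/2-4}\big)\Big\}.
\end{equation}
On the support of $\psi_\infty$ we have $|F^{(l)}(s)|\le C_K|s|^{(2-l)_+}$. Each term then has at least two factors covered by \eqref{eq:Lp}, and their exponents $1/p$ can be chosen to sum to $1$. So $\psi_\infty$ contributes at most $C_K\langle y\rangle^{-n}$. Summing \eqref{eq:scale} over $r$ gives the bounds in (a) and (b).

For the limit, decompose the Fourier transform of $L^2/(\sigma|k|^2)$ on $\mathbb R^m$ in the same way, using all $r\in2^{\Z}$. This transform is a positive multiple of $|y|^{2-m}$. In both decompositions, the scales with $r|y|/L\notin[1/M,M]$ contribute $O(M^{-1}|y|^{2-m})$. At each of the boundedly many other scales, the integrands differ by $o(r^{-2})$, so the integrals differ by $o(|y|^{2-m})$. Now let $M\to\infty$.
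\end{proof}

Let $G=\sum_{n\ge0}D^{*n}$ and $g=G-\delta=D*G$. Call a function $f\ge0$ on $\Z^d$ \emph{$K$-regular} if
\[
f(x)\le K\eps\,\phi(\pr x)\quad\text{and}\quad\bar f(y)\le KL^{-m}\phi(y)\qquad\text{for all }x,y.
\]

\begin{lemma}\label{l:green}
The function $g$ is $C$-regular. If $f\ge0$ and $\bar f\le K(\delta+L^{-m}\phi)$, then
\begin{equation}\label{eq:triangle}
\sup D^{*i}*f^{*3}\le C_{i,K}\sup D^{*i}\qquad\text{for }i\ge0.
\end{equation}
\end{lemma}

\begin{proof}
The function $\bar D$ satisfies the assumptions of Lemma~\ref{l:dec}(a) with $K=C$. For (SO) this is standard. For (NN), $\bar D$ is a probability measure that gives mass at least $1/28$ to each unit vector of $\Z^7$. Hence $\bar G\le C(\delta+L^{-m}\phi)$. Since $D\le C\eps\phi^2\circ\pr$ and $\bar D\le CL^{-m}\phi^2$, the regularity of $D*G$ follows from \eqref{eq:phi}.

Young's inequality and \eqref{eq:phi} give $\bar f^{*3}\le C_K(\delta+L^{-m})$. The support of $D^{*i}$ projects into a ball of radius $C_iL$, and \eqref{eq:triangle} follows.
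\end{proof}

We will also use the classical bound $g(x)\lesssim(1+|x|)^{2-d}$.

\subsection{Loop percolation tools}
A loop $\ell$ through $x_1$ has a representative based at $x_1$, and $\nu(\ell)\le\lambda\eps^{n(\ell)-1}$. Cut this representative at its first visits to other given sites. For distinct $x_1,\dots,x_k$ with $k\ge2$, this yields
\begin{equation}\label{eq:cycle}
\nu(x_1,\dots,x_k\in\ell)\le\frac\lambda\eps\sum_\sigma\prod_{i=1}^kg(x_{\sigma(i)}-x_i),
\end{equation}
where $\sigma$ runs over the permutations with a single cycle. In particular, $J(x)=\nu(0,x\in\ell)\one_{x\ne0}$ satisfies
\begin{equation}\label{eq:J}
J\le\lambda g^2/\eps\le C\lambda\eps\,\phi^2\circ\pr,\qquad\bar J\le C\lambda L^{-m}\phi^2,\qquad\|J\|_1\le C\lambda .
\end{equation}
Since $\sum_{n\ge i}n^2D^{*n}\le C_iD^{*i}*G^{*3}$, Lemma~\ref{l:green} also gives
\begin{equation}\label{eq:moment}
\int n(\ell)^2\,\one\{0\in\ell,\ n(\ell)\ge i\}\,\nu(d\ell)\le C_i\frac\lambda\eps\sup D^{*i}.
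\end{equation}
For $i=2$ the right side is at most $C\lambda$. Hence the kernel $T(a,b,c)=\one_{a=b=c}+\nu(a,b,c\in\ell)$ satisfies $\|T\|:=\sum_{b,c}T(0,b,c)\le C$ for $\lambda\le2$.

A \emph{chain} from a set $X$ to a set $Y$ is a sequence $\ell_1,\dots,\ell_k$, $k\ge0$, of different loops of the soup such that consecutive members of $X,\ell_1,\dots,\ell_k,Y$ intersect. Two copies of a loop count as different. After deleting superfluous loops, we may choose distinct \emph{junctions} $y_0\in X,\dots,y_k\in Y$ with $y_{i-1},y_i\in\ell_i$, and we always do so. We write $X\lr Y$ if a chain exists. We say that $X\lr Y$ \emph{off} $A$ if $X$, $Y$ and all loops of some chain are disjoint from $A$. We say that $X\lr Y$ \emph{through} $A$ if $X\lr Y$, but not off $A$. Put $\tau^A(v,x)=\P(v\lr x\text{ off }A)$.

The Mecke formula and the BK inequality for Poisson processes \cite{Ber96} give the following bound. The probability that the soup contains loops $\ell_j\in\Lambda_j$ and chains from $u_i$ to $v_i$, with no loop used twice, is at most
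\begin{equation}\label{eq:BK}
\prod_j\nu(\Lambda_j)\prod_i\tau(v_i-u_i).
\end{equation}
The analogous bound holds for chains of restricted length. Attaching a shortest chain from $v$ to a chain from $0$ to $u$, we get
\begin{equation}\label{eq:tree}
\P(u,v\in\cC(0))\le\sum_{a,b,c}\tau(a)T(a,b,c)\tau(u-b)\tau(v-c).
\end{equation}
Singling out a loop that meets $A$, we get
\begin{equation}\label{eq:through}
\tau(x-v)-\tau^A(v,x)\le\sum_{z\in A}\sum_{a,b}\tau(a-v)T(a,b,z)\tau(x-b).
\end{equation}

Finally, let $\nu'\ge\nu$ be the intensity of another soup, and $\Delta=J'-J$. Cutting a chain at its first loop from the added soup $\nu'-\nu$ gives $\tau'\le\tau+\tau*\Delta*\tau'$. Comparison with the empty soup, and iteration, give respectively
\begin{equation}\label{eq:sprinkle}
\tau\le\delta+J*\tau,\qquad\qquad\tau'\le\sum_{n\ge0}(\tau*\Delta)^{*n}*\tau\quad\text{if }\chi\|\Delta\|_1<1.
\end{equation}
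Thus $\chi'=\infty$ implies $\chi\ge1/\|\Delta\|_1$. In particular $\lambda_\#\ge c$, and $\chi\ge c/(\lambda_\#-\lambda)$ for $\lambda<\lambda_\#$. So $\chi=\infty$ at $\lambda_\#$.

\section{The two-point function}\label{s:two}

The goal of this section is the following description of $\tau$, which is uniform up to $\alpha_\#$.

\begin{theorem}\label{thm:OZ}
Assume \eqref{eq:setting}. Then $\lambda_\#\le1+C\eps$, and $\tau-\delta$ is $C$-regular for all $\lambda<\lambda_\#$. Moreover, $\hat\tau=\beta/(1-\hat\Sigma)$ for a number $\beta\in[\frac12,2]$ and a symmetric function $\Sigma$ with
\[
|\Sigma(x)|\lesssim(1+|x|)^{4-2d},\qquad1-\hat\Sigma(k)\gtrsim|k|^2\quad\text{on }[-\pi,\pi]^d.
\]
\end{theorem}

For $f:\Z^d\to\mathbb R$, define
\[
\|f\|=|f(0)|+\sup_{y\in\Z^m}\frac{L^m}{\phi(y)^2}\sum_{x\ne0:\ \pr x=y}|f(x)|.
\]
By \eqref{eq:phi} and \eqref{eq:J},
\[
\|f*f'\|\le C\|f\|\,\|f'\|,\qquad\sum_x\langle\pr x\rangle^2|f(x)|\le C\|f\|,\qquad\|J\|\le C\lambda.
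\]
The next proposition is proved in Section~\ref{s:lace}.

\begin{proposition}\label{p:lace}
Let $\lambda\le2$, $\lambda<\lambda_\#$ and $\eps\le c_K$, and suppose that
\begin{equation}\label{eq:boot}
\bar\tau\le K(\delta+L^{-m}\phi).
\end{equation}
Then there are symmetric functions $\Pi,\Psi,\Psi^*$ with $\tau=\Pi+\Psi*\tau$ and
\[
(1-C_K\eps)\lambda D\le\Psi^*\le J,\qquad\|\Pi-\delta\|+\|\Psi-\Psi^*\|\le C_K\eps .
\]
If in addition $\tau(x)\lesssim(1+|x|)^{-a}$ with $0<a\le d-2$, then $|\Pi(x)|+|\Psi(x)|\lesssim(1+|x|)^{-2a}$.
\end{proposition}

Since $\tau-\delta\le J*\tau$, the bounds \eqref{eq:boot}, \eqref{eq:J} and \eqref{eq:phi} imply that $\tau-\delta$ is $CK$-regular.

\begin{proof}[Proof of Theorem~\ref{thm:OZ}]
\emph{Step 1: improvement of \eqref{eq:boot}.} Assume the hypotheses of Proposition~\ref{p:lace}. Then $\Pi$ has the convolution inverse $\Pi^{-1}=\sum_n(\delta-\Pi)^{*n}$. Define $\beta$ and $\Sigma$ by
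\[
\Pi^{-1}*(\delta-\Psi)=\beta^{-1}(\delta-\Sigma),\qquad\Sigma(0)=0.
\]
Then $(\delta-\Sigma)*\tau=\beta\delta$ and $|\beta-1|+\|\Sigma-\Psi^*\|\le C_K\eps$. In particular $1-\hat\Sigma(0)=\beta/\chi>0$, which forces $\lambda\le1+C_K\eps$. It also gives, for $k\in[-\pi,\pi]^m$,
\[
1-\hat{\bar\Sigma}(k)\ge\sum_x\Sigma(x)\big(1-\cos(k\cdot\pr x)\big)\ge(c\lambda-C_K\eps)\big(|Lk|^2\wedge1\big).
\]
If $\lambda$ is below a small constant, we use instead that $\|\Sigma\|_1\le\frac12$. For $\eps\le c_K$ we also have $|\bar\Sigma|\le CL^{-m}\phi^2$. As $m>6$, the function $\bar\Sigma$ therefore satisfies the assumptions of Lemma~\ref{l:dec}(a), with a constant that does not depend on $K$. Hence \eqref{eq:boot} holds with a constant $K_0\ge1$ that depends only on $m$. From now on, $K=2K_0$.

\emph{Step 2: continuity.} The values $\lambda<\lambda_\#\wedge2$ at which \eqref{eq:boot} holds with $K_0$ form an interval containing $0$. It is relatively closed, since $\tau$ is increasing and left-continuous in $\lambda$. Let $\lambda$ belong to it, and apply \eqref{eq:sprinkle} with $\lambda'>\lambda$. In the projection of the $n$-th term, evaluated at $y$, one of the $2n+1$ factors has displacement at least $|y|/(2n+1)$. So for $n\ge1$ this term is at most $(M(\lambda'-\lambda))^n\phi(y)$, where $M$ depends on $\chi$, $m$ and $L$. Thus \eqref{eq:boot} holds with $2K_0$ for $\lambda'$ close to $\lambda$, and then with $K_0$ by Step 1.

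Consequently the interval is $[0,\lambda_\#\wedge2)$, and $\lambda_\#\le1+C\eps$. This completes the proof for (SO).

\emph{Step 3: from $\Z^7$ to $\Z^d$ for \textup{(NN)}.} For symmetric $f$ we have $\sum_x|x|^2|f(x)|=\sum_x|\pr x|^2|f(x)|\le C\|f\|$, and hence $\sum_x(1-\cos k\cdot x)|f(x)|\le C\|f\|\,|k|^2/d$. Since $1-\hat D(k)\ge c|k|^2/d$, the argument of Step 1 gives $1-\hat\Sigma(k)\ge c|k|^2/d$ on $[-\pi,\pi]^d$.

If all coordinates of $x$ are nonnegative, then $\|\pr x\|_1=\|x\|_1$. By symmetry, the bound
\begin{equation}\label{eq:a}
\tau(x)\lesssim(1+|x|)^{-a}
\end{equation}
therefore holds with $a=5$. Suppose that it holds with an integer $a\in[5,d-2]$. Proposition~\ref{p:lace} and the inequality
\[
|f^{*n}(x)|\le n\|f\|_1^{n-1}\sup_{|y|\ge|x|/n}|f(y)|,
\]
applied to $f=\delta-\Pi$, give $|\Sigma(x)|\lesssim(1+|x|)^{-2a}$. Hence
\[
\sum_x(1+|x|)^{2a+2}\Sigma(x)^2\lesssim\sum_x(1+|x|)^2|\Sigma(x)|\lesssim1 .
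\]
If $a\le d-4$, Lemma~\ref{l:dec}(b) in dimension $d$ now gives \eqref{eq:a} with $a+1$. By induction we reach $a=d-3$, so that $|\Sigma(x)|\lesssim(1+|x|)^{6-2d}$. For $d>10$ this is enough for Lemma~\ref{l:dec}(a), which gives \eqref{eq:a} with $a=d-2$. The claimed bound on $\Sigma$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}, with $\alpha_\#$ in place of $\alpha_c$]
Let $\lambda\uparrow\lambda_\#$ along a sequence on which $\beta$ and $\Sigma$ converge pointwise. The limits obey the bounds of Theorem~\ref{thm:OZ}, and $\hat\Sigma(0)=1$ because $\chi\to\infty$. By left-continuity and dominated convergence, the two-point function at $\lambda_\#$ is the inverse Fourier transform of $\beta/(1-\hat\Sigma)$. As $\Sigma$ is symmetric and has a finite second moment, $1-\hat\Sigma(k)\sim\sigma|k|^2$, and $\sigma>0$. Lemma~\ref{l:dec}(a) in dimension $d$ finishes the proof.
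\end{proof}

\section{Lace expansion and spanning trees}\label{s:lace}

Throughout this section we assume the hypotheses of Proposition~\ref{p:lace}. In particular, all clusters are finite.

\subsection{Expansion over pivotal loops}
A loop $\ell$ of a configuration $\omega$ is \emph{pivotal} for $v\lr B$ if this connection holds in $\omega$ but not in $\omega-\ell$. All chains use the pivotal loops in the same order. Let $E(v,B;A)$ be the event that $v\lr B$ through $A$, and that no pivotal loop $\ell$ satisfies $v\lr\ell$ through $A$ in $\omega-\ell$.

A connection can leave a pivotal loop at several sites. To select one, we order the sites of each loop uniformly at random, and let $\int\nu(d\ell)$ include the average over this order. For $y\in\ell$, let $\cA(v,\ell,y)$ be the union of $\cC(v)$ and the clusters of those sites of $\ell$ that precede $y$. Here $\ell$ is not added to the configuration.

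\begin{lemma}\label{l:step}
With $\cA=\cA(v,\ell,y)$,
\[
\P(v\lr x\text{ through }A)=\P\big(E(v,x;A)\big)+\int\nu(d\ell)\sum_{y\in\ell}\E\big[\one_{E(v,\ell;A)}\one_{y\notin\cA}\,\tau^{\cA}(y,x)\big].
\]
\end{lemma}

\begin{proof}
If $v\lr x$ through $A$ and $E(v,x;A)$ fails, there is a first pivotal loop $\ell$ with $v\lr\ell$ through $A$ in $\omega-\ell$. Conversely, the existence of such a loop implies that $v\lr x$ through $A$. The pivotal loops before $\ell$ are exactly those for $v\lr\ell$ in $\omega-\ell$. Hence $\ell$ is this first loop if and only if $\omega-\ell$ satisfies $E(v,\ell;A)$, $v\nleftrightarrow x$ and $\ell\lr x$. Apply the Mecke formula, and let $y$ be the first site of $\ell$ connected to $x$. The last two conditions become $x\notin\cA$ and $y\lr x$.

Now condition on $\cA$ and on the loops that meet it. This determines $E(v,\ell;A)$, and the other loops form a soup on the complement of $\cA$.
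\end{proof}

For $y\notin A$ we have $\tau^A(y,x)=\tau(x-y)-\P(y\lr x\text{ through }A)$, so the lemma can be iterated. Let $\omega_0,\omega_1,\dots$ be independent soups. Put $v_0=0$ and $A_0=\Z^d$. Given loops $\ell_j$ and sites $v_j$, let $A_{j+1}=\cA(v_j,\ell_j,v_{j+1})$, computed in $\omega_j$, and
\[
F_j=\{\omega_j\in E(v_j,\ell_j;A_j),\ v_{j+1}\in\ell_j\setminus A_{j+1}\}.
\]
With $v_{N+1}=x$, define
\begin{align*}
\Psi_N(x)&=\int\prod_{j\le N}\nu(d\ell_j)\sum_{v_1,\dots,v_N}\P(F_0\cap\dots\cap F_N),\\
\Pi_N(x)&=\int\prod_{j<N}\nu(d\ell_j)\sum_{v_1,\dots,v_N}\P\big(F_0\cap\dots\cap F_{N-1}\cap\{\omega_N\in E(v_N,x;A_N)\}\big).
\end{align*}
These functions are symmetric, and we will see that they are summable. Starting from $\tau(x)=\P(0\lr x\text{ through }\Z^d)$, we obtain
\begin{equation}\label{eq:remainder}
\Big|\tau-\sum_{n\le N}(-1)^n(\Pi_n+\Psi_n*\tau)\Big|\le\Psi_N*\tau\le\|\Psi_N\|_1 .
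\end{equation}

We classify the \emph{levels} $j=0,\dots,N$ of a configuration that contributes to $\Psi_N(x)$ or $\Pi_N(x)$. Put $B_j=\ell_j$, except that $B_N=\{x\}$ for $\Pi_N$.

Level $0$ is \emph{simple} if $0\in B_0$. Otherwise it is \emph{doubled}. In that case there is no pivotal loop, so Menger's theorem, applied in the intersection graph of the loops, gives two chains from $0$ to $B_0$ with no common loop.

For $j\ge1$, let $S_j$ be the last pivotal loop for $v_j\lr B_j$ in $\omega_j$, or $S_j=\{v_j\}$ if there is none. Since $v_j\notin A_j$, the definition of $E$ shows that $v_j\lr S_j$ off $A_j$. There are two cases.
\begin{itemize}
\item The level is \emph{simple} if some chain from $S_j$ to $B_j$ has no loop that meets $A_j$. Then there is a chain from $v_j$ to a site of $B_j\setminus A_j$. As the connection is through $A_j$, there is also a site $z_j\in B_j\cap A_j$. Put $Z_j=B_j$.
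\item Otherwise the level is \emph{doubled}. Then $S_j\cap B_j=\emptyset$, and Menger's theorem gives two chains from $S_j$ to $B_j$ with no common loop. They share no loop with a chain from $v_j$ to $S_j$. Some loop $Z_j$ of the first chain contains a site $z_j\in A_j$.
\end{itemize}
In both cases $z_j\ne v_j$.

\subsection{Reduction to diagrams}
A \emph{diagram} is a finite multigraph $H$ with two distinguished vertices $o,t$, possibly equal, that is $3$-edge-connected once an edge $ot$ is added. Let $v(H)$ and $e(H)$ be the numbers of its vertices and edges, and let $b(H)=e(H)-v(H)+1$ be its cycle rank. For an even function $f\ge0$ on a lattice, put
\[
H_f(x)=\sum_{(x_u):\ x_o=0,\ x_t=x}\ \prod_{\text{edges }uw}f(x_u-x_w).
\]

\begin{lemma}\label{l:diagrams}
Let $f=(\tau-\delta)\vee g$ and $N+s\ge1$. The contribution to $\Pi_N$ or $\Psi_N$ of the configurations with $s$ doubled levels is bounded by a sum of at most $C^{N+1}$ terms $\eps^{N+s-b(H)}H_f$. Each $H$ is a diagram with $e(H)\le C(N+1)$.
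\end{lemma}

\begin{proof}
\emph{Step 1: nodes and links.} Call the sets $\{0\}$ and $B_j$ \emph{nodes}, and likewise $S_j$ and $Z_j$ for each doubled level $j\ge1$. The chains selected above, cut at $Z_j$ when level $j$ is doubled, are the \emph{links}. Links may be empty. If level $0$ is simple, we join $\{0\}$ to $B_0$ by two empty links. For $j\ge1$, the link that starts at $v_j$ is attached to the node $B_{j-1}$.

Each level $j<N$ receives one more link. The site $z_{j+1}\in A_{j+1}$ is connected in $\omega_j$ to $v_j$ or to $B_j$. Take a shortest chain in $\omega_j$ from $z_{j+1}$ to the union of the nodes of level $j$ and the loops of its links. By minimality it uses none of these loops. It ends on a node, or on a loop of a link. In the second case, we make that loop a node and split the link. The new chain joins this node to $Z_{j+1}$.

The end junctions of the links, and the site $x\in B_N$, are the \emph{marks} of the nodes. Every node that is a loop has at least two distinct marks. For $\ell_j$ this holds because $v_{j+1}\notin\cC(v_j)$, for $S_j$ because it is pivotal, and for the others because the junctions of a chain are distinct.

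\emph{Step 2: connectivity.} Let $\Gamma$ be the multigraph of nodes and links, with an extra edge $e_*$ from $B_N$ to $\{0\}$. For $N=0$ it consists of three parallel edges. Consider the following operation: subdivide $e_*$, keep the name $e_*$ for the half that ends at $\{0\}$, and join the new vertex either to an old vertex or to a second new vertex that subdivides another edge.

Adding a simple level is one such operation, with new vertex $B_j$. Adding a doubled level is two operations. The first creates $Z_j$. The second creates $B_j$ and joins it to $S_j$, which subdivides the edge from $B_{j-1}$ to $Z_j$.

The operation creates no cut vertex. It also preserves $3$-edge-connectivity. Indeed, a cut that separates old vertices keeps at least three edges, and a nonempty set of new vertices has three or four boundary edges. So $\Gamma$ is $3$-edge-connected and has no cut vertex. Its degrees are $3$ or $4$.

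Replace every node that is a loop by a cycle, with one vertex for each incident edge, in any order. The result $\Gamma'$ is again $3$-edge-connected. A cut that splits none of these cycles is a cut of $\Gamma$. A cut that splits two of them has at least four edges. A cut that splits exactly one contains two of its edges, and it contains a further edge because that node is not a cut vertex of $\Gamma$.

\emph{Step 3: the bound.} Fix the type of $\Gamma$ and the positions of all marks. By \eqref{eq:BK} and the independence of the $\omega_j$, the contribution is at most a product with a factor $\tau$ for each link and a factor $\nu(\ell\text{ contains the marks})$ for each loop node. Specify which links are empty and which marks of each node coincide. Then apply \eqref{eq:cycle} to the distinct marks, and fix a cyclic order for each loop node. There are at most $C^{N+1}$ choices in all.

Form $\Gamma'$ using these orders, with equal marks placed consecutively. Contract the empty links and the cycle edges between equal marks, and delete $e_*$. Contraction preserves $3$-edge-connectivity, so we obtain a diagram $H$, with $o$ and $t$ the ends of $e_*$. Summing over the positions gives the bound $(2/\eps)^qH_f(x)$, where $q\le C(N+1)$ is the number of loop nodes.

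\emph{Step 4: the power of $\eps$.} It remains to show that $b(H)\ge q+N+s$. Marks at different sites are different vertices of $H$. So the loop nodes give edge-disjoint cycles in $H$, and these are independent. If two connected edge-disjoint graphs share at least two vertices, the cycle rank of their union exceeds the sum of their cycle ranks.

The part $H_j$ of $H$ that comes from level $j$ is connected. If the level is doubled, $H_j$ is the union of two connected graphs: the part coming from one of the two chains, with whatever is attached to its loops, and the rest. They share the two distinct end junctions of that chain. So each doubled level gains one. For $j\ge1$, the graph $H_j$ shares the vertices at $v_j\ne z_j$ with $H_0\cup\dots\cup H_{j-1}$. This gains $N$ more.
\end{proof}

\subsection{Packing spanning trees}
We use the following theorem of Nash-Williams \cite{NW61} and Tutte \cite{Tut61}. \emph{A finite multigraph has three edge-disjoint spanning trees if, for every $k$, every partition of its vertices into $k+1$ classes is crossed by at least $3k$ edges.}

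\begin{lemma}\label{l:trees}
Let $H$ be a diagram with $v$ vertices and $e$ edges. Let $w>0$ and $M\ge1$, and let $f\ge0$ be even, with $f\le M$ and $w\sum_yf(y)^{3/2}\le M^{3/2}$. If $o=t$, then $w^{v-1}H_f(0)\le M^e$. If $o\ne t$, then
\[
w^{v-2}H_f(x)\le e^2M^e\sup_{|y|\ge|x|/e}f(y)^2 .
\]
\end{lemma}

\begin{proof}
Let $o\ne t$. Since $H$ is $2$-edge-connected, it contains two edge-disjoint paths from $o$ to $t$. In each term of $H_f(x)$, each path has an edge with displacement at least $|x|/e$. Fix these two edges, for which there are at most $e^2$ choices, and bound their factors by the supremum. Let $H'$ be obtained by deleting them and merging $o$ and $t$ into a root.

Partition the vertices of $H'$ into $k+1$ classes, and suppose that $j\le2$ of the deleted edges cross the partition. In $H$, each of the $k$ classes without the root has at least three boundary edges. At least $j$ of the two paths leave the class of the root and return to it, so this class has at least $2j$ boundary edges. The number of crossing edges of $H'$ is therefore at least
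\[
\frac{3k+2j}2-j=\frac{3k}2 .
\]
Apply the theorem of Nash-Williams and Tutte to $H'$ with all edges doubled. We obtain spanning trees $T_1,T_2,T_3$ of $H'$ such that each edge $a$ lies in $n_a\le2$ of them. Writing $f_a$ for the factor of $a$, we have
\[
\prod_af_a=\prod_{a:\,n_a=0}f_a\ \prod_{i=1}^3\Big(\prod_{a\in T_i}f_a^{3/n_a}\Big)^{1/3}.
\]
Integrate each of the $v-2$ free vertices against $w$ times counting measure, and use H\"older's inequality. An integral over a rooted tree factorizes along its edges. The result is thus at most $\prod_a\|f\|_{3/n_a}$, with norms taken for the same measure. Each of these norms is at most $M$, because $3/n_a\in\{\frac32,3,\infty\}$.

If $o=t$, use the same argument without deleting any edge.
\end{proof}

\subsection{Proof of Proposition~\ref{p:lace}}
The function $f$ of Lemma~\ref{l:diagrams} is $C_K$-regular. Given a diagram $H$, fix a spanning tree and the projections of all the vertices. Use the pointwise bound on $f$ for the $b(H)$ edges outside the tree, and sum over the fibers of $\pr$ along the tree. This gives
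\[
\overline{H_f}\le C_K^{e(H)}\eps^{b(H)}L^{-m(v(H)-1)}H_\phi .
\]
By \eqref{eq:phi}, Lemma~\ref{l:trees} applies to $\phi$ with $w=L^{-m}$ and $M=C$. If $o=t$, then $H_f$ is supported at $0$. In both cases we get $\|H_f\|\le C_K^{e(H)}\eps^{b(H)}$. Hence, for $N+s\ge1$,
\begin{equation}\label{eq:Ns}
\big\|\text{part of $\Pi_N$ or $\Psi_N$ with $s$ doubled levels}\big\|\le C_K^{N+1}\eps^{N+s}.
\end{equation}
Put $\Pi=\sum_N(-1)^N\Pi_N$ and $\Psi=\sum_N(-1)^N\Psi_N$. Then \eqref{eq:remainder} gives $\tau=\Pi+\Psi*\tau$.

The part of $\Pi_0$ with $s=0$ is $\delta$. The part of $\Psi_0$ with $s=0$ is
\[
\Psi^*(x)=\int\nu(d\ell)\,\one_{0,x\in\ell}\,\P\big(x\notin\cA(0,\ell,x)\big)\le J(x).
\]
The bond $\{0,x\}$ contributes $\lambda D(x)(1-\tau(x))\ge(1-C_K\eps)\lambda D(x)$ to it. Together with \eqref{eq:Ns}, this proves the first assertion.

For the second, apply Lemma~\ref{l:trees} on $\Z^d$ to $f/\eps$, with $w=\eps$. We may take $M=C_K$, since regularity gives $f/\eps\le C_K$ and
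\[
\eps\sum_x(f(x)/\eps)^{3/2}\le C_K\sum_y\bar f(y)\phi(y)^{1/2}\le C_K .
\]
For $x\ne0$, the contribution in Lemma~\ref{l:diagrams} is therefore at most
\[
C_K^{N+1}\eps^{N+s-1}\sup\big\{f(y)^2:|y|\ge c|x|/(N+1)\big\}.
\]
If $f(y)\lesssim(1+|y|)^{-a}$, the sum over $N$ and $s$ is $\lesssim(1+|x|)^{-2a}$. No further smallness of $\eps$ is needed here, because $a$ enters only through a factor $(N+1)^{2a}$. Finally, $\Psi^*\le2g^2/\eps$. \qed

\section{Proofs of Theorems~\ref{thm:sharp} and~\ref{thm:reg}}\label{s:sharp}

From now on we assume \eqref{eq:setting}. We start with the susceptibility, following \cite{AN84}.

\begin{lemma}\label{l:chi}
For all $\kappa\ge0$ and $\lambda<\lambda_\#$, we have $c\le(\lambda_\#-\lambda)\chi\le2$.
\end{lemma}

\begin{proof}
The lower bound was noted after \eqref{eq:sprinkle}. When $\lambda$ increases, the bond $\{u,v\}$ is added at rate $D(v-u)$. We count only the connections created by one new bond. By Fatou's lemma, the lower right derivative of $\chi$ is at least
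\[
\sum_{u,v,x}D(v-u)\,\E\big[\one_{u\in\cC(0)}\tau^{\cC(0)}(v,x)\big].
\]
By \eqref{eq:through}, this is at least $\chi^2$ minus
\[
\sum_{u,v,x,z,a,b}D(v-u)\,\P(u,z\in\cC(0))\,\tau(a-v)T(a,b,z)\tau(x-b).
\]
Insert \eqref{eq:tree}. The lines that end at $0$ and at $x$ each sum to $\chi$. Once the displacements inside the two kernels $T$ are fixed, the other lines form a convolution. So the last sum is at most $\chi^2\|T\|^2\sup D*\tau^{*3}$, which is at most $C\eps\chi^2$ by \eqref{eq:triangle}. Thus the increasing function $-1/\chi$ has derivative at least $\frac12$ almost everywhere. Integrate from $\lambda$ to $\lambda_\#$.
\end{proof}

In the next two lemmas, $s\in[\frac12,1)$ and $1+\kappa'=(1+\kappa)/s$, so that $\mu_{\kappa'}(\ell)=s^{n(\ell)}\mu_\kappa(\ell)$.

\begin{lemma}\label{l:lip}
We have $s^{-2}\le\alpha_\#(\kappa')/\alpha_\#(\kappa)\le1+C(1-s)$.
\end{lemma}

\begin{proof}
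The lower bound holds because $\mu_{\kappa'}\le s^2\mu_\kappa$. Let $\alpha=\alpha_\#(\kappa)$, and compare the intensities $\alpha\mu_{\kappa'}\le\alpha\mu_\kappa$. Since $1-s^n\le n(1-s)$, the bound \eqref{eq:moment} gives $\|\Delta\|_1\le C(1-s)$. As $\chi(\alpha,\kappa)=\infty$, it follows from \eqref{eq:sprinkle} that $\chi(\alpha,\kappa')\ge c/(1-s)$. The value of $\lambda$ at $(\alpha,\kappa')$ is $s^2\lambda_\#(\kappa)\ge c$. So Lemma~\ref{l:chi} for $\kappa'$ gives
\[
\frac{\alpha_\#(\kappa')}\alpha-1\le\frac C{\chi(\alpha,\kappa')}\le C(1-s).\qedhere
\]
\end{proof}

The following comparison adapts the argument of \cite{Van23}.

\begin{lemma}\label{l:ghost}
If $\theta(\alpha,\kappa)<1-s$, then $\chi(\alpha,\kappa')<\infty$.
\end{lemma}

\begin{proof}
Color each site green independently with probability $1-e^{-h}$. Choose $h>0$ so small that $\cC(0)$ has no green site with probability at least $s$. Let $\P^*$ be $\P_{\alpha,\kappa}$ conditioned on this event. Then $\P^*(|\cC(0)|\ge n)\le e^{-hn}/s$.

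Enumerate all loops. Explore $\cC(0)$ by repeatedly checking whether the first unchecked loop that meets the current cluster $U$ is present. Given the past, the odds under $\P^*$ that this loop $\ell$ is present are
\[
(e^{\nu(\ell)}-1)\,\frac{q(U\cup\ell)}{q(U)}.
\]
Here $q(X)$ is the unconditioned probability that $X$ is not connected to a green site by unchecked loops other than $\ell$. The Harris inequality gives $q(U\cup\ell)\ge s^{|\ell|}q(U)$. So the odds are at least
\[
s^{n(\ell)}(e^{\nu(\ell)}-1)\ge\exp\big(s^{n(\ell)}\nu(\ell)\big)-1,
\]
and the right side gives the odds under $\P_{\alpha,\kappa'}$. Use one uniform variable to decide the presence of $\ell$ in both models. Every loop that meets the final $\P^*$-cluster is eventually checked, so this cluster contains the $\P_{\alpha,\kappa'}$-cluster. The latter therefore has finite mean.
\end{proof}

Let $t\in(0,1]$ and $1-s=ct$, with $c$ small. Lemma~\ref{l:lip} gives $(1+t)\alpha_\#(\kappa)>\alpha_\#(\kappa')$, and then Lemma~\ref{l:ghost} gives
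\begin{equation}\label{eq:thetalower}
\theta\big((1+t)\alpha_\#(\kappa),\kappa\big)\ge ct .
\end{equation}
This proves Theorem~\ref{thm:sharp}, and so completes the proof of Theorem~\ref{thm:two}. Theorem~\ref{thm:reg} is now Lemma~\ref{l:lip}. \qed

\section{Proof of Theorem~\ref{thm:value}}\label{s:value}

Here $\eps=1/(2d)$. Write $\|J\|_1=\lambda+j$, where $j$ is the contribution of the loops of length at least four. We compute $j$, and then show that
\begin{equation}\label{eq:crit}
\lambda+j=1+\tfrac32\eps+O(\eps^2)\qquad\text{at }\alpha=\alpha_c .
\end{equation}

\subsection{Loops of length four}
We have $\sup D^{*i}\le C_i\eps^{\lceil i/2\rceil}$, since a walk with given endpoints uses each freely chosen coordinate at least twice. So the integral in \eqref{eq:moment} is $O(\eps)$ for $i=4$ and $O(\eps^2)$ for $i=6$.

By translation invariance, a closed walk of length $n$ from $0$ that visits $k$ sites contributes $\alpha\eps^n(1+\kappa)^{-n}k(k-1)/n$ to $\|J\|_1$. For $n=4$, the numbers of such walks with $k=2,3,4$ are $2d$, $4d(2d-1)$ and $2d(2d-2)$. Hence
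\[
j=\frac{6\lambda\eps}{(1+\kappa)^2}+O(\eps^2).
\]
Given \eqref{eq:crit}, the critical value of $\lambda$ is $1+(\frac32-6(1+\kappa)^{-2})\eps+O(\eps^2)$, which is the theorem.

\subsection{The lower bound in \eqref{eq:crit}}
An edge carries a bond with probability $p=1-e^{-\lambda\eps}$. The junctions of a chain are distinct, so after a bond there are at most $2d-1$ edges available for the next bond. Count chains according to which steps are bonds and which are longer loops. This shows that $\chi<\infty$ if the matrix
\[
\begin{pmatrix}(2d-1)p&j\\2dp&j\end{pmatrix}
\]
has spectral radius less than one, that is, if $(2d-1)p+j+pj<1$. This inequality therefore fails at $\alpha_c$. We know that $\lambda\le1+C\eps$ and $j=O(\eps)$ there. It follows first that $\lambda=1+O(\eps)$, and then that $\lambda+j\ge1+\frac32\eps-C\eps^2$.

\subsection{The upper bound in \eqref{eq:crit}}
Let $\lambda<\lambda_\#$ with $\lambda=1+O(\eps)$. Since $\chi(1-\hat\Psi(0))=\hat\Pi(0)>0$, the bound \eqref{eq:Ns} gives
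\begin{equation}\label{eq:01}
\hat\Psi_0(0)-\hat\Psi_1(0)\le1+C\eps^2 .
\end{equation}
Put $Q(x)=\one_{x\ne0}\int(|\ell|-1)\one_{0,x\in\ell}\,\nu(d\ell)$. Both $J$ and $Q$ differ from $\lambda D$ by $O(\eps)$ in $\ell^1$.

Let $a_{i,l}=D^{*i}*\tau^{*l}(0)$. By \eqref{eq:sprinkle} and \eqref{eq:triangle}, for $i,l\in\{1,2\}$,
\[
a_{i,l}\le a_{i,l-1}+\lambda a_{i+1,l}+C\eps^2,\qquad a_{3,l}\le C\eps^2 .
\]
As $a_{1,0}=0$ and $a_{2,0}=\eps$, both $a_{1,1}$ and $a_{2,2}$ are at most $\eps+C\eps^2$. Using \eqref{eq:triangle} again, and $\tau-\delta\le C\eps$, we obtain
\begin{equation}\label{eq:Q}
Q*\tau(0)\le\eps+C\eps^2,\qquad Q*Q*\tau*\tau(0)\le\eps+C\eps^2 .
\end{equation}

Suppose that $0,x\in\ell$, $x\ne0$ and $x\in\cA(0,\ell,x)$. Then $x$ is connected to another site of $\ell$. Translating $x$ to the origin, we get $\hat\Psi^*(0)\ge\lambda+j-Q*\tau(0)$.

For the doubled part of $\Psi_0(x)$, let $\ell_0$ be a bond $\{a,x\}$ with $a\in\cN$ and $x\ne0$. Require at least two copies of the bond $\{0,a\}$, and that $x\notin\cC(0)$. Summed over $a$ and $x$, this contributes at least
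\[
2d(2d-1)\,\lambda\eps\,\frac{(\lambda\eps)^2}2\,(1-C\eps)\ge\frac\eps2-C\eps^2 .
\]
Hence $\hat\Psi_0(0)\ge\lambda+j-\frac12\eps-C\eps^2$.

In $\hat\Psi_1(0)$, the configurations with a doubled level contribute $O(\eps^2)$ by \eqref{eq:Ns}. If both levels are simple, then $0\in\ell_0\setminus\{v_1\}$. Moreover, there are sites $a\ne z_1$ of $\ell_1$ and $w\in\ell_0\setminus\{v_1\}$ such that $v_1\lr a$ in $\omega_1$, $w\lr z_1$ in $\omega_0$, and $v_2\in\ell_1\setminus\{a\}$. Translating $v_1$ to the origin bounds this contribution by $Q*Q*\tau*\tau(0)$. So $\hat\Psi_1(0)\le\eps+C\eps^2$ by \eqref{eq:Q}.

Insert both estimates into \eqref{eq:01} and let $\lambda\uparrow\lambda_\#$. \qed

\section{Critical exponents}\label{s:exp}

We now prove Theorem~\ref{thm:exp}. The estimate for $\chi$ is Lemma~\ref{l:chi}, and the lower bound for $\theta$ is \eqref{eq:thetalower}. We drop $\kappa$ from the notation.

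\subsection{Cluster size and percolation probability}
We use the entropy method of \cite{DM23,Hut22}. Let $t\le\frac12$, $\alpha=(1-t)\alpha_c$, and $\alpha'=(1+t)\alpha_c=u\alpha$. Process the sites of $\cC(0)$ one at a time, revealing the new loops through each. Stop when the cluster is exhausted or $n$ sites have been processed. By the chain rule, the relative entropy of the law of this record under $\P_\alpha$, with respect to its law under $\P_{\alpha'}$, is at most
\[
(u-1-\log u)\,\nu(0\in\ell)\,\chi(\alpha)\le Ct .
\]
Relative entropy dominates the squared Hellinger distance. So $(\sqrt{\P_{\alpha'}(F)}-\sqrt{\P_\alpha(F)})^2\le Ct$ for $F=\{|\cC(0)|\ge n\}$. With Markov's inequality,
\[
\P_{\alpha'}(|\cC(0)|\ge n)\le\frac{2\chi(\alpha)}n+Ct\le\frac C{tn}+Ct .
\]
Letting $n\to\infty$ completes \eqref{eq:gammabeta}. Taking $t=\frac12n^{-1/2}$ gives the upper bound in \eqref{eq:delta}.

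For the lower bound, take $t=cn^{-1/2}$ with $c$ small. The upper bound just proved gives $\E_\alpha[|\cC(0)|\one_{|\cC(0)|<n}]\le C\sqrt n\le\chi(\alpha)/2$. Also $\E_\alpha|\cC(0)|^2\le\|T\|\chi(\alpha)^3$ by \eqref{eq:tree}. By the Cauchy--Schwarz inequality,
\[
\P_{\alpha_c}(|\cC(0)|\ge n)\ge\P_\alpha(|\cC(0)|\ge n)\ge\frac c{\chi(\alpha)}\ge cn^{-1/2}.
\]

\subsection{The intrinsic metric}
From now on $\P=\P_{\alpha_c}$ and $r$ is large. Let $\dist(x,y)$ be the least number of loops in a chain from $x$ to $y$. A \emph{geodesic} is the sequence of junctions of a chain of this length.

We use the following Markov property. Condition on the loops that meet the intrinsic ball of radius $k-1$ around $0$. They determine the ball of radius $k$. The other loops form a restricted soup, and after step $k$ a geodesic from $0$ uses only those loops. Let $\gamma(l)$ be the supremum, over all restrictions of the soup to a set of loops, of the probability that some site has intrinsic distance $l$ from $0$.

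\begin{lemma}\label{l:intrinsic}
For $l\ge1$, we have $\gamma(l)\lesssim1/l$, and
\[
\E\,\#\{y:\dist(0,y)\le l\}\lesssim l,\qquad\E\sum_{y:\,\dist(0,y)\le l}(|y|\wedge r)^6\lesssim l^4+l^2r^3 .
\]
\end{lemma}

\begin{proof}
The first bound is proved as in \cite{KN09}. If distance $3l$ is reached and $|\cC(0)|<\eta l^2$, then some intrinsic sphere with radius in $[l,2l]$ has at most $\eta l$ sites. The Markov property at the first such radius and \eqref{eq:delta} give
\[
\gamma(3l)\le\eta l\,\gamma(l)^2+C\eta^{-1/2}l^{-1}.
\]
With $\eta=M^{-4/3}$ and $M$ large, induction gives $\gamma(3^k)\le M3^{-k}$.

Delete each loop independently with probability $1/(2l)$. A given chain of at most $l$ loops survives with probability at least $\frac12$. So $\P(\dist(0,y)\le l)\le2\tau(y)$, where in the rest of this proof $\tau$, $\chi$ and $\Sigma$ refer to $\alpha=(1-\frac1{2l})\alpha_c$. As $\chi\asymp l$, the second bound follows.

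Let $\Sigma'$ be obtained from $\Sigma$ by moving all its mass outside $\{|x|\le r\}$ to the origin. Consider Fourier variables along the first axis, with $|k|\le3/r$. By Theorem~\ref{thm:OZ} we have $|\Sigma(x)|\lesssim(1+|x|)^{-d-3}$, and hence $|\hat\Sigma-\hat\Sigma'|\lesssim k^2/r$. Also $1-\hat\Sigma=\beta/\hat\tau\ge\beta/\chi$. So both $1-\hat\Sigma$ and $1-\hat\Sigma'$ are $\gtrsim\chi^{-1}+k^2$, and $\hat\tau$ differs from $\beta/(1-\hat\Sigma')$ by $O(\chi^2r^{-3})$.

The derivatives of $\hat\Sigma'$ of orders $1,\dots,6$ are $\lesssim|k|,1,1,r,r^2,r^3$ respectively. For orders $1$ and $3$ this uses that $\Sigma'$ is even. The sixth derivative of $1/(1-\hat\Sigma')$ is therefore
\[
\lesssim\chi^4+\chi^3r+\chi^{5/2}r^2+\chi^2r^3\lesssim\chi^4+\chi^2r^3 .
\]
The sixth central difference of $\hat\tau$ at $0$, with step $k\le1/r$, now gives
\[
\sum_y(1-\cos ky_1)^3\tau(y)\lesssim r^{-6}(\chi^4+\chi^2r^3).
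\]
The average of $(1-\cos ky_1)^3$ over $k\in[0,1/r]$ is at least $cr^{-6}(|y_1|\wedge r)^6$. By symmetry, the last bound follows.
\end{proof}

\subsection{The one-arm probability}
We begin with the lower bound in \eqref{eq:arm}. Let $X$ be the number of sites of $\cC(0)$ with $r\le|y|\le2r$. Theorem~\ref{thm:two} gives $\E X\gtrsim r^2$, and
\[
W(b):=\sum_{|y|\le2r}\tau(y-b)\lesssim r^2(1+|b|/r)^{2-d}.
\]
By \eqref{eq:tree} and the inequality $2W(b)W(c)\le W(b)^2+W(c)^2$, we have $\E X^2\le\|T\|\sup\tau*W^2\lesssim r^6$. Hence $\P(X>0)\gtrsim r^{-2}$.

The upper bound is a chaining argument, as in Kolmogorov's continuity criterion. Since $\gamma(\lfloor r^2\rfloor)\lesssim r^{-2}$, we only need to consider geodesics $y_0=0,\dots,y_n$ with $n\le r^2$, $|y_n|\ge r$, and $|y_i|<r$ for $i<n$. Put $y_i=0$ for $i<0$. For $l=l_0,2l_0,4l_0,\dots$, where $l_0=\lceil r^{11/10}\rceil$, let $Y_l$ be the mean of the $y_i$ with $n-2l<i\le n-l$. There are two cases.

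\emph{Case 1: $|y_n-Y_{l_0}|>r/2$.} Then $|y_n-y_i|>r/2$ for some $i\ge(n-2l_0)\vee0$. Let $\rho=r^{4/5}$. Cut a loop based at $0$ where it first leaves the ball of radius $\rho/2$. This shows that the loops through $0$ of diameter larger than $\rho$ have intensity $\lesssim\rho^{2-d}\le r^{-4}$. Since $\sum_{|u|<r}\tau(u)\lesssim r^2$, the probability that a geodesic as above uses such a loop is $\lesssim r^{-2}$, by \eqref{eq:BK}.

If it uses none, then the part after $y_i$ begins with $20$ consecutive pieces, each with at most $2l_0$ loops and displacement at least $\rho$. By Lemma~\ref{l:intrinsic},
\[
\E\,\#\{y:\dist(0,y)\le2l_0,\ |y|\ge\rho\}\lesssim\rho^{-6}(l_0^4+l_0^2\rho^3)\lesssim r^{-1/5}.
\]
By the BK inequality, this event has probability $\lesssim r^2(r^{-1/5})^{20}=r^{-2}$.

\emph{Case 2: $|Y_{l_0}|\ge r/2$.} Since $Y_l=0$ for $l\ge r^2$, there is a scale $l<r^2$ with $|Y_l-Y_{2l}|\ge cr(l/r^2)^{1/54}$. Define
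\[
X_l=\sum_{(u,u')}(1+2l\one_{u=0})\,(|u'-u|\wedge r)^6 .
\]
The sum is over the pairs for which some geodesic from $0$ visits $u$ within $r^2$ steps, visits $u'$ at most $3l$ steps later, and then continues for $l$ more steps. The sites that enter $Y_l$ and $Y_{2l}$ are within distance $2r$ of each other, and the extra weight at $u=0$ accounts for negative indices. So Jensen's inequality gives $X_l\ge cl^2r^6(l/r^2)^{1/9}$.

On the other hand, the Markov property at $u'$ and then at $u$, together with Lemma~\ref{l:intrinsic}, gives
\[
\E X_l\lesssim r^2\,(l^4+l^2r^3)\,l^{-1}.
\]
By Markov's inequality, the probability of Case 2 is at most a constant times
\[
\sum_l\Big(\frac l{r^4}+\frac1{rl}\Big)\Big(\frac{r^2}l\Big)^{1/9}\lesssim r^{-2},
\]
where the sum is over the scales $l=2^kl_0<r^2$. This proves \eqref{eq:arm}, and with it Theorem~\ref{thm:exp}. \qed

\begin{thebibliography}{BDKM26}
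\bibitem[AN84]{AN84} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).
\bibitem[Ber96]{Ber96} J. van den Berg, A note on disjoint-occurrence inequalities for marked Poisson point processes, \emph{J. Appl. Probab.} 33 (1996).
\bibitem[BDKM26]{BDKM26} V. Betz, A. Drewitz, A. Klippel and C. M\"onch, (Non-)coincidence of critical parameters for Poisson zoos and loop soup percolation on $\Z^d$, $d>4$, and $\mathbb T_d$, $d\ge3$, arXiv:2608.11198.
\bibitem[CFHJ25]{CFHJ25} M. Cabezas, A. Fribergh, M. Heydenreich and A. A. J\'arai, Bi-infinite incipient cluster in high dimensions, arXiv:2506.06559.
\bibitem[CD25]{CD25} Z. Cai and J. Ding, One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions, \emph{Probab. Theory Related Fields} 191 (2025).
\bibitem[Cha17]{Cha17} Y. Chang, Supercritical loop percolation on $\Z^d$ for $d\ge3$, \emph{Stochastic Process. Appl.} 127 (2017).
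\bibitem[CDL24]{CDL24} Y. Chang, H. Du and X. Li, Percolation threshold for metric graph loop soup, \emph{Bernoulli} 30 (2024).
\bibitem[CS16]{CS16} Y. Chang and A. Sapozhnikov, Phase transition in loop percolation, \emph{Probab. Theory Related Fields} 164 (2016).
\bibitem[DM23]{DM23} V. Dewan and S. Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, \emph{Probab. Theory Related Fields} 185 (2023).
\bibitem[DH22]{DH22} M. Dickson and M. Heydenreich, The triangle condition for the marked random connection model, arXiv:2210.07727.
\bibitem[DMPS26]{DMPS26} H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.
\bibitem[EGPS25]{EGPS25} D. van Engelenburg, C. Garban, R. Panis and F. Severo, One-arm exponents of high-dimensional percolation revisited, arXiv:2510.21595.
\bibitem[Gao26]{Gao26} Y. Gao, On loop-soup clusters in three dimensions and higher, arXiv:2610.38510.
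\bibitem[Har08]{Har08} T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals, \emph{Ann. Probab.} 36 (2008).
\bibitem[HHS03]{HHS03} T. Hara, R. van der Hofstad and G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models, \emph{Ann. Probab.} 31 (2003).
\bibitem[HS90]{HS90} T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, \emph{Comm. Math. Phys.} 128 (1990).
\bibitem[HHLM19]{HHLM19} M. Heydenreich, R. van der Hofstad, G. Last and K. Matzke, Lace expansion and mean-field behavior for the random connection model, arXiv:1908.11356.
\bibitem[Hut22]{Hut22} T. Hutchcroft, On the derivation of mean-field percolation critical exponents from the triangle condition, \emph{J. Stat. Phys.} 189 (2022).
\bibitem[Jae79]{Jae79} F. Jaeger, Flows and generalized coloring theorems in graphs, \emph{J. Combin. Theory Ser. B} 26 (1979).
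\bibitem[KN09]{KN09} G. Kozma and A. Nachmias, The Alexander--Orbach conjecture holds in high dimensions, \emph{Invent. Math.} 178 (2009).
\bibitem[KN11]{KN11} G. Kozma and A. Nachmias, Arm exponents in high dimensional percolation, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem[LJL13]{LJL13} Y. Le Jan and S. Lemaire, Markovian loop clusters on graphs, \emph{Illinois J. Math.} 57 (2013).
\bibitem[LS23]{LS23} Y. Liu and G. Slade, Gaussian deconvolution and the lace expansion, arXiv:2310.07635.
\bibitem[Lup16]{Lup16} T. Lupu, From loop clusters and random interlacements to the free field, \emph{Ann. Probab.} 44 (2016).
\bibitem[MS26]{MS26} L. Makowiec and A. Sapozhnikov, Critical curve of loop percolation on the $d$-regular tree, arXiv:2606.27520.
\bibitem[NW61]{NW61} C. St. J. A. Nash-Williams, Edge-disjoint spanning trees of finite graphs, \emph{J. London Math. Soc.} 36 (1961).
\bibitem[Tut61]{Tut61} W. T. Tutte, On the problem of decomposing a graph into $n$ connected factors, \emph{J. London Math. Soc.} 36 (1961).
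\bibitem[Van23]{Van23} H. Vanneuville, Exponential decay of the volume for Bernoulli percolation via stochastic comparison, arXiv:2304.12110.
\bibitem[Vog26]{Vog26} Q. Vogel, $1+o(1)$ asymptotics for loop percolation in five and higher dimensions, 2026.
\bibitem[Wer21]{Wer21} W. Werner, On clusters of Brownian loops in $d$ dimensions, in \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.
\end{thebibliography}

\end{document}
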